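# Generic global existence and scattering for the focusing Calogero–Moser derivative NLS at arbitrary mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing Calogero–Moser derivative NLS is mass-critical, and above mass $2\pi$ it has smooth solutions that blow up. We prove that such behaviour is exceptional: an open dense set of data in $L^2(\mathbb R)$, and in every $H^s(\mathbb R)$ with $s\ge0$, gives global solutions that scatter. The proof rests on an explicit formula that needs neither chirality nor smallness. The formula also gives local well-posedness for all data in the critical space $L^2(\mathbb R)$, the exact lifespan, and soliton resolution for every solution. On a nonzero background we settle a problem left open by Sun: global well-posedness fails for explicit rational data, and the sharp threshold for chiral data is $\|u_0-1\|_{L^2}^2=2\pi$.

## 1. Introduction

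We study
$$\partial_tu=i\partial_x^2u+2u\,\partial_x\Pi(|u|^2),\qquad x\in\mathbb R.\tag{1}$$
Here $D=-i\partial_x$, $\Pi=1_{(0,\infty)}(D)$, and $X$ denotes multiplication by $x$. We write $\langle f,g\rangle=\int f\bar g$, and $\|\cdot\|$ for the $L^2$ norm or the operator norm. Functions in $L^2_+=\Pi L^2$ are called *chiral*. We put $L^2_-=(1-\Pi)L^2$ and $H^s_+=H^s\cap L^2_+$.

The ground states form the set
$$\mathcal M=\{e^{i\theta}\rho^{-1/2}Q((x-y)/\rho):\ \theta,y\in\mathbb R,\ \rho>0\},\qquad Q=\frac{\sqrt2}{x+i},\qquad \|Q\|^2=2\pi .$$

### 1.1 Previous results

**Well-posedness.** For chiral data, Gérard and Lenzmann [GL] proved global well-posedness in $H^1_+$ for mass at most $2\pi$. Killip, Laurens and Vişan [KLV] proved it in $L^2_+$ for mass below $2\pi$. Without chirality, local well-posedness is known in subcritical Sobolev spaces [dMP, CFL]. Hadama [H] proved well-posedness and scattering for small data in $L^2$. See also [KLMV] for small chiral data and [Ch] for the defocusing equation.

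**Above mass $2\pi$.** There are multi-solitons with growing Sobolev norms [GL], other unbounded solutions [HK], and smooth solutions that blow up in finite time [KKK, JK]. Single-bubble blow-up rates are classified in [JKKK]. To my knowledge it was not known whether blow-up can be stable, or how a typical large solution behaves.

**Soliton resolution.** Kim and Kwon [KK] proved it for $H^1$ blow-up solutions, and for global $H^1$ solutions with $xu\in L^2$. Tian and Zhang [TZ] study large chiral $L^2$ data. Their resolution theorem requires structural hypotheses on the data and further rigidity or endpoint conditions.

**Nonzero background.** Sun [S] developed the local theory, an explicit formula and the dark multi-solitons for $|u|\to1$ at infinity. Global well-posedness is stated there as an open problem.

### 1.2 New results

For $w\in L^2$, let $L_w=D-w\Pi\bar w$ be the Lax operator. We let it act on all of $L^2(\mathbb R)$, and show in Section 2 that it is self-adjoint. Put
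$$M_\kappa=e^{i\kappa x^2/2},\qquad A_\kappa(u)=M_\kappa^*L_{M_\kappa u}M_\kappa .$$
Formally $A_\kappa(u)=L_u+\kappa X$. Define
$$\Sigma(u)=\{(\kappa,\lambda)\in\mathbb R^2:\ \lambda\text{ is an eigenvalue of }A_\kappa(u)\}.$$
Let $I(u)$ be the largest interval containing $0$ such that $A_{1/(2t)}(u)$ has no eigenvalue for any nonzero $t\in I(u)$.

Let $W_\pm(w)$ be the strong limit of $e^{isL_w}e^{-isD}$ as $s\to\pm\infty$. For $u_0\in L^2$ and nonzero $t\in I(u_0)$, set
$$U(t)=e^{it\partial_x^2}\Omega_t^*,\qquad \Omega_t=M_\kappa^*\,W_{\operatorname{sgn}t}(M_\kappa u_0)\,M_\kappa,\qquad \kappa=\frac1{2t},\tag{2}$$
and set $U(0)=\Omega_0=1$.

**Theorem 1 (critical well-posedness and exact lifespan).** *Let $u_0\in L^2(\mathbb R)$. Then $I(u_0)$ is open, $U(t)$ is unitary, and $u(t)=U(t)u_0$ belongs to $C(I(u_0);L^2)$. Moreover:*

1. *If $u_0\in H^3$, then $u$ is the maximal classical solution of (1). In particular its lifespan is exactly $I(u_0)$.*
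2. *Let $I'\subset I(u_0)$ be a compact interval. On some $L^2$ neighbourhood of $u_0$, all solutions exist on $I'$, and the solution map into $C(I';L^2)$ is Lipschitz.*
3. *If $u_0\in H^k$ with $k\in\mathbb N$, then $u$ is locally bounded in $H^k$.*

Thus, as in [KLV], solutions with rough data are given by the unique continuous extension of the classical flow.

**Theorem 2 (soliton resolution for all $L^2$ data).** *Let $u_0\in L^2(\mathbb R)$ and $T=\sup I(u_0)\in(0,\infty]$. Let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $A_{1/(2T)}(u_0)$, which means $L_{u_0}$ if $T=\infty$. There are $u_+\in L^2$ and parameters $\theta_j(t),\rho_j(t),x_j(t)$ such that, as $t\uparrow T$,*
$$u(t)=e^{it\partial_x^2}u_++\sum_{j=1}^N\frac{e^{i\lambda_jx+i\theta_j(t)}}{\sqrt{\rho_j(t)}}\,Q\Big(\frac{x-x_j(t)}{\rho_j(t)}\Big)+o_{L^2}(1),$$
*with $x_j(t)/(2t)\to\lambda_j$, $\rho_j(t)/t\to0$ and $\|u_0\|^2=2\pi N+\|u_+\|^2$.*

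*If $T<\infty$, then $N\geq1$, and exactly one bubble concentrates at each of the distinct points $2T\lambda_j$. If $T=\infty$, then $u$ scatters, meaning that $e^{-it\partial_x^2}u(t)$ converges in $L^2$, if and only if $N=0$. The corresponding statements hold for negative times.*

To state the main result, let $\mathcal H$ be $L^2$ or $L^2_+$, and let $Y=\{u\in\mathcal H:x^2u\in L^2\}$ with its natural norm. A *random datum in $\mathcal H$* is a series $u_*+\sum_n\xi_ne_n$ that converges almost surely in $Y$, where

- $u_*,e_n\in Y$, and the real span of the $e_n$ is dense in $\mathcal H$;
- the $\xi_n$ are independent real random variables with densities.

Every nondegenerate Gaussian measure on $Y$ arises in this way.

**Theorem 3 (main theorem).** *Let $\mathcal G\subset L^2(\mathbb R)$ be the set of data whose solution is global and scatters in both time directions.*

1. *$\mathcal G\cap H^s$ is open and dense in $H^s(\mathbb R)$ for every $s\ge0$. Every random datum in $L^2$ lies in $\mathcal G$ almost surely.*
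2. *$\mathcal G$ contains all data of mass below $2\pi$. The solution map $\mathcal G\to L^\infty(\mathbb R;L^2)$ is locally Lipschitz. Solutions with data in $\mathcal G\cap H^k$, $k\in\mathbb N$, are bounded in $H^k$ for all time.*
3. *For every $s\ge0$, the data in $H^s_+$ with global solutions form a dense $G_\delta$ subset of $H^s_+$. Every random datum in $L^2_+$ gives a global solution almost surely.*
4. *On the nonempty open set $\{u_0\in H^1_+:\langle Du_0,u_0\rangle<\frac12\|u_0\|_{L^4}^4\}$, every global solution satisfies $\|u(t)\|_{H^s}\to\infty$ as $|t|\to\infty$, for all $s>0$.*

So every blow-up solution and every multi-soliton in $L^2$ can be turned into a scattering solution by an arbitrarily small change of the data. In the chiral class global existence is still generic. Scattering is not generic there, because by parts 3 and 4 norm growth is generic on an open set.

**Theorem 4 (nonzero background).** *If $u_0\in1+H^3_+$ and $\|u_0-1\|^2<2\pi$, then the solution is global and $u-1$ is bounded in $H^3$.*

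*For every $\varepsilon>0$ there is a rational $u_0\in1+H^\infty_+$ with $\|u_0-1\|^2<2\pi+\varepsilon$ such that $\|\partial_xu(t)\|\to\infty$ in finite time. Also, the solution with*
$$u_0(x)=\frac{x^2+ix+4i}{(x+i)(x+1+2i)}$$
*blows up in this sense at some time $T\in(0,1]$.*

Theorems 1–3 concern the zero background only.

### 1.3 Facts used

A *classical solution* is a solution $u\in a+C(I;H^3)$, where either $a=0$, or $a$ is a constant and $u-a$ is chiral.

**(F1)** Classical solutions exist and are unique on a time interval depending only on $a$ and $\|u_0-a\|_{H^3}$. Chirality is preserved. See [dMP], [GL] and [S, Proposition 1.1 and §4.1].

**(F2)** Along a classical solution, $\partial_tL_u=[B,L_u]$ on $H^1(\mathbb R)$, where $B=u\Pi\bar u_x-u_x\Pi\bar u+i(u\Pi\bar u)^2$. Moreover $P:=B-iL_u^2=i\partial_x^2+2u\partial_x\Pi\bar u$. No chirality is needed [S, §3.1].

**(F3)** Every nonzero $f\in H^1(\mathbb R)$ with $Df=f\,\Pi|f|^2$ belongs to $\mathcal M$. This is the uniqueness of zero-energy states [GL].

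**(F4)** Let $H$ be self-adjoint with spectral projections $E$, and let $G$ be bounded. Suppose $\|E(\Delta)G^*\|^2\le c|\Delta|$ for all intervals $\Delta$. Then $\int\|Ge^{-isH}f\|^2ds\le2\pi c\|f\|^2$. See Kato [K] and [RS, Theorem XIII.25].

Several ideas come from earlier work. Identity (5) goes back to Wu [W] and to [GL]. Frank and Read [FR] developed the scattering theory of the chiral Lax operator. Identity (10) is the mechanism behind Gérard's explicit formula [G, KLV], and we prove it with Sun's difference quotients [S]. Section 3 uses Kato's method of smooth perturbations.

## 2. The Lax operator with an $L^2$ potential

For $\operatorname{Im}z\ge0$, put
$$R_0(z)f(x)=i\int_{-\infty}^xe^{iz(x-y)}f(y)\,dy,\qquad K_w(z)=\Pi\bar wR_0(z)w\Pi .$$
Then $\|R_0(z)\|_{L^1\to L^\infty}\le1$. The operator $K_w(z)$ is Hilbert–Schmidt, since the kernel of $\bar wR_0(z)w$ is bounded by $|w(x)w(y)|$. For $\operatorname{Im}z>0$, we have $R_0(z)=(D-z)^{-1}$, and this maps $L^1+L^2$ into $L^2\cap L^\infty$.

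Define
$$\operatorname{Dom}L_w=\{f\in L^2\cap L^\infty:\ Df-w\Pi(\bar wf)\in L^2\}.$$
This is $H^1$ if $w$ is bounded. Elements of the domain have $f'\in L^1+L^2$, so they are continuous and vanish at infinity. For $f\in\operatorname{Dom}L_v$ and $h\in\operatorname{Dom}L_w$, integration by parts gives
$$\langle L_vf,h\rangle-\langle f,L_wh\rangle=\langle\Pi\bar wf,\Pi\bar wh\rangle-\langle\Pi\bar vf,\Pi\bar vh\rangle.\tag{3}$$
In particular $L_w$ is symmetric.

Let $\operatorname{Im}z>0$ and $K_w(z)g=g$. Then $f=R_0(z)wg$ satisfies $\Pi\bar wf=g$ and $L_wf=zf$, so $f=0$ and $g=0$. Hence $1-K_w(z)$ is invertible, and direct substitution gives
$$(L_w-z)^{-1}=R_0(z)+R_0(z)w\,(1-K_w(z))^{-1}\,\Pi\bar wR_0(z).\tag{4}$$
The same argument applies in the lower half-plane. So $L_w$ is self-adjoint. By (4), it depends continuously on $w\in L^2$ in the norm resolvent sense.

The next lemma shows that there are no resonances on the real axis, even without decay of $w$.

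**Lemma 5.** *Let $w\in L^2$ and $\lambda\in\mathbb R$. Then $1-K_w(\lambda)$ fails to be invertible if and only if $\lambda$ is an eigenvalue of $L_w$. Every eigenfunction satisfies*
$$|\langle\phi,w\rangle|^2=2\pi\|\phi\|^2.\tag{5}$$
*Hence the eigenvalues are simple, and there are at most $\|w\|^2/(2\pi)$ of them.*

*Proof.* Replacing $w$ by $e^{-i\lambda x}w$, we may assume $\lambda=0$. Write $K=K_w(0)$ and $b=\Pi\bar w$. From the kernel,
$$K-K^*=i\langle\cdot,b\rangle b.\tag{6}$$

If $\phi$ is an eigenfunction and $g=\Pi\bar w\phi$, then $\phi=R_0(0)wg$. So $g\neq0$ and $Kg=g$.

Conversely, suppose $Kg=g\ne0$. By (6), $\int wg=\langle g,b\rangle=0$. Put
$$\phi(x)=i\int_{-\infty}^xwg=-i\int_x^\infty wg,\qquad h=\bar w\phi .$$
Then $\phi\in L^\infty$, $\Pi h=g$ and $D\phi=wg$. It remains to show that $\phi\in L^2$ and that (5) holds. Let $\epsilon_\ell=\|w\|_{L^2(|x|>\ell)}$.

*Step 1: some decay.* The operator $\Pi$ is bounded on $L^2(\langle x\rangle^{2/3}dx)$, since the weight is $A_2$. Let $\omega=\min(\langle x\rangle,n)^{1/3}$. Splitting $h$ into its parts on $\langle x\rangle\le n$ and $\langle x\rangle>n$ gives $\|\omega\Pi h\|\le C\|\omega h\|$, uniformly in $n$. So for $|x|\ge\ell$,
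$$\omega(x)|\phi(x)|\le\epsilon_\ell\|\omega g\|\le C\epsilon_\ell\|w\|\,\|\omega\phi\|_\infty .$$
Fix $\ell$ with $C\epsilon_\ell\|w\|\le\frac12$. Then $\|\omega\phi\|_\infty\le\langle\ell\rangle^{1/3}\|\phi\|_\infty$ for every $n$. Hence $|\phi|\lesssim\langle x\rangle^{-1/3}$ and $\langle x\rangle^{1/3}h\in L^2$.

*Step 2: a virial identity.* Let $p(x)=\langle x/r\rangle^{-1/2}$ and $\Psi(x)=\int_0^xp$. By Step 1, $J_r:=\int p|\phi|^2$ is finite and $\Psi|\phi|^2$ vanishes at infinity. Since $(|\phi|^2)'=-2\operatorname{Im}(\bar h\,\Pi h)$,
$$J_r=2\operatorname{Im}\int\Psi\,\bar h\,\Pi h=\frac1{2\pi}\iint\frac{\Psi(x)-\Psi(y)}{x-y}\,\overline{h(x)}h(y)\,dx\,dy.\tag{7}$$

To justify the second equality, note that the quotient is the average of $p$ between $x$ and $y$. Suppose $|x|\le|y|$. If $|x-y|\le|y|/2$, then $p\le Cp(y)$ on that interval. Otherwise the average is at most $\frac2{|y|}\int_{-|y|}^{|y|}p\le Cp(y)$. So the quotient is at most $C\sqrt{p(x)p(y)}$, with $C$ independent of $r$.

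The last two expressions in (7) are therefore continuous in $h\in L^2(\langle x\rangle^{2/3}dx)$. For test functions they agree, by symmetrizing the kernel $\frac12\delta+\frac i{2\pi}\operatorname{p.v.}\frac1{x-y}$ of $\Pi$. This proves (7).

The same bound gives
$$J_r\le C\Big(\int\sqrt p\,|h|\Big)^2\le C\Big(\int_{|x|\le\ell}|h|+\epsilon_\ell J_r^{1/2}\Big)^2 .$$
Taking $\ell$ large, we see that $J_r$ is bounded uniformly in $r$. So $\phi\in L^2$ and $h\in L^1$. Letting $r\to\infty$ in (7) gives (5).

By (5), the functional $\langle\cdot,w\rangle$ is injective on each eigenspace. Bessel's inequality bounds the number of eigenvalues. ∎

Put $\Theta_{\kappa,\lambda}=e^{i\kappa x^2/2-i\lambda x}$. Then $(\kappa,\lambda)\in\Sigma(u)$ exactly when $0$ is an eigenvalue of $L_{\Theta_{\kappa,\lambda}u}$.

**Lemma 6.** *Let $u_n\to u$ in $L^2$ and $\epsilon_n\ge0$. Suppose that $(\kappa_n,\lambda_n)$ has no limit point in $\Sigma(u)$. Then the operators $1-K_{M_{\kappa_n}u_n}(\lambda_n+i\epsilon_n)$ have uniformly bounded inverses for large $n$. In particular, $\Sigma(u)$ is compact.*

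*Proof.* It suffices to prove the bound along a subsequence of any given subsequence. Conjugation by $\Theta_{\kappa_n,\lambda_n}$ turns the operator into $1-\Pi_nV_n\Pi_n$, where
$$\Pi_n=1_{(0,\infty)}(D-\kappa_nX+\lambda_n),\qquad V_n(x,y)=i\,\overline{u_n(x)}\,e^{-\epsilon_n(x-y)}u_n(y)1_{y<x}.$$
We may assume $\epsilon_n\to\epsilon\in[0,\infty]$. Then $V_n$ converges in Hilbert–Schmidt norm to some $V$, with $V=0$ if $\epsilon=\infty$. If $\Pi_n\to\Pi_\infty$ strongly, then $\Pi_nV_n\Pi_n\to\Pi_\infty V\Pi_\infty$ in norm. So it is enough to find such a limit with $1-\Pi_\infty V\Pi_\infty$ invertible.

If $(\kappa_n,\lambda_n)$ converges, its limit lies outside $\Sigma(u)$. Invertibility follows from Lemma 5 when $\epsilon=0$, and from the argument before (4) when $0<\epsilon<\infty$.

Otherwise we may assume that $r_n=|(\kappa_n,\lambda_n)|\to\infty$ and $(\kappa_n,\lambda_n)/r_n\to(\alpha,\beta)\ne0$. Then
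$$r_n^{-1}(D-\kappa_nX+\lambda_n)\to\beta-\alpha X$$
on the Schwartz class $\mathcal S$, which is a common core. So the convergence holds in the strong resolvent sense. The limit has trivial kernel, and therefore $\Pi_n$ converges strongly to multiplication by $1_{\beta>\alpha x}$.

The kernel of $\Pi_\infty V\Pi_\infty$ is then supported in $y<x$ and bounded by $|u(x)u(y)|$. Its $k$-th power has norm at most $\|u\|^{2k}/(k-1)!$, so the Neumann series converges.

Finally, take $u_n=u$ and $\epsilon_n=0$. By Lemma 5, every sequence in $\Sigma(u)$ must have a limit point in $\Sigma(u)$. ∎

## 3. Wave operators

Let $J\subset\mathbb R$ be open. Call $w$ *$(C,J)$-regular* if
$$\|(L_w-\lambda-i\epsilon)^{-1}\|_{L^1\to L^\infty}\le C\qquad\text{for all }\lambda\in J,\ \epsilon>0.$$
Lemma 6 and (4) give the following statement.

**(R)** *Let $Z\subset\mathbb R$ be closed, and suppose that $Z\times\bar J$ does not meet $\Sigma(u)$. Then there is $C$ such that, for all $v$ in an $L^2$ neighbourhood of $u$, the set $\Sigma(v)$ does not meet $Z\times\bar J$, and $M_\kappa v$ is $(C,J)$-regular for all $\kappa\in Z$.*

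Write $E_w$ for the spectral projections of $L_w$.

**Lemma 7.** *Let $v$ and $w$ be $(C,J)$-regular, and put $d=2C(\|v\|+\|w\|)\|v-w\|$. Then*
$$\sup_s\|E_w(J)(e^{isL_w}e^{-isL_v}-1)E_v(J)\|\le d.\tag{8}$$
*If $J=\mathbb R$, then $W_\pm(w)$ exist, are unitary, and satisfy $W_\pm(w)^*L_wW_\pm(w)=D$. In that case $\|W_\pm(w)-W_\pm(v)\|\le d$, and*
$$\|(W_\pm(w)-1)f\|^2\le2C\|w\|^2\int_0^\infty\|\Pi\bar we^{\mp isD}f\|^2ds.\tag{9}$$

*Proof.* Let $\eta\in L^2\cap L^\infty$ and $h\in L^2$. By Stone's formula, the spectral measure of $\eta h$ has density at most $C\|\eta\|^2\|h\|^2/\pi$ on $J$. So (F4) gives
$$\int_{\mathbb R}\|\eta\,e^{-isL_w}E_w(J)f\|^2ds\le2C\|\eta\|^2\|f\|^2 .$$
By monotone convergence this holds for all $\eta\in L^2$. The same bound holds for $v$.

Put $f_s=e^{-isL_v}E_v(J)f$ and $h_s=e^{-isL_w}E_w(J)h$, with $f$ and $h$ in the respective domains. By (3),
$$\Big|\frac d{ds}\langle f_s,h_s\rangle\Big|\le\|(w-v)f_s\|\,\|wh_s\|+\|vf_s\|\,\|(w-v)h_s\|.$$
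Integration and the Cauchy–Schwarz inequality give (8).

Now let $J=\mathbb R$ and compare $w$ with the zero potential, which is $(1,\mathbb R)$-regular. By (3), the derivative is bounded by $\|\Pi\bar we^{-isD}f\|\,\|we^{-isL_w}h\|$. The two factors have $L^2(ds)$ norms $O(\|f\|)$ and $O(\|h\|)$.

Integrate over $[s_1,s_2]$ and take the supremum over unit vectors $h$, or over unit vectors $f$. This shows that both $e^{isL_w}e^{-isD}$ and its adjoint converge strongly, and it gives (9). The limits are therefore unitary, and they intertwine the two groups.

Finally, (8) with $J=\mathbb R$ gives $\|e^{isL_w}-e^{isL_v}\|\le d$ for all $s$. Hence $\|W_\pm(w)-W_\pm(v)\|\le d$. ∎

## 4. The explicit formula and the proof of Theorem 1

Let $u$ be a classical solution and put $v=u-a$. The operator $B(t)$ in (F2) is skew-adjoint. It is bounded on $H^j$ for $0\le j\le2$, and norm continuous in $t$. Solve $\partial_t\mathcal V=B\mathcal V$ with $\mathcal V(0)=1$, and put $\mathcal U(t)=\mathcal V(t)e^{-itL_{u_0}^2}$.

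By (F2), $\mathcal U(t)$ is unitary on $L^2$ and strongly continuous on $H^2$, with
$$\partial_t\,\mathcal Uf=P\,\mathcal Uf\quad(f\in H^2),\qquad L_{u(t)}=\mathcal U(t)L_{u_0}\mathcal U(t)^*.$$
Equation (1) reads $\partial_tv=Pv$, because $\Pi(a\bar u_x)=0$. Hence $v(t)=\mathcal U(t)v(0)$.

The operator $H_t^0=e^{-it\partial_x^2}Xe^{it\partial_x^2}$ is the closure of $X+2tD$ on $\mathcal S$. Put $H_t=H_t^0-2t\,u_0\Pi\bar u_0$. The perturbation is bounded, so $\mathcal S$ is also a core for $H_t$.

**Lemma 8.** *Throughout the lifespan of a classical solution,*
$$\mathcal U(t)^*X\,\mathcal U(t)=H_t.\tag{10}$$
*If $a=0$, this lifespan is contained in $I(u_0)$, and $\mathcal U(t)$ equals the operator $U(t)$ of (2).*

*Proof.* Since $e^{isX}De^{-isX}=D-s$,
$$\frac is[e^{-isX},P]=e^{-isX}\big(2D-s-2u\,\mu_s(D)\bar u\big),\qquad \mu_s(\xi)=\frac{\xi_+-(\xi-s)_+}s\in[0,1].$$
As $s\to0$, this converges to $2L_u$, strongly and boundedly from $H^1$ to $L^2$. So for $f\in\mathcal S$,
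$$\frac is\big(\mathcal U(t)^*e^{-isX}\mathcal U(t)-e^{-isX}\big)f=\int_0^t\mathcal U(\tau)^*\frac is[e^{-isX},P(\tau)]\,\mathcal U(\tau)f\,d\tau\longrightarrow2tL_{u_0}f .$$
Thus $\mathcal U(t)f\in\operatorname{Dom}X$, and the two sides of (10) agree on the core $\mathcal S$. This proves (10).

Now let $a=0$ and $t\ne0$. Then $H_t=2tA_{1/(2t)}(u_0)$. By (10) this operator has no eigenvalue, so the lifespan lies in $I(u_0)$.

Identity (10) determines $\mathcal U(t)$ only up to a unimodular multiplier. We fix the multiplier by looking at large negative frequencies. Let $\hat f\in C_c^\infty$, $f^s=e^{-isX}f$ and $h^s(\tau)=e^{i(\tau-t)\partial_x^2}f^s$. Then
$$\partial_\tau\big(\mathcal U(\tau)^*h^s(\tau)\big)=-2\,\mathcal U(\tau)^*\,u\,\partial_x\Pi(\bar uh^s).$$
As $s\to+\infty$, the frequencies of $h^s$ are $-s+O(1)$. Only frequencies of $\bar u$ above $s-O(1)$ therefore contribute. Also $\|h^s\|_\infty=O(1)$, $\|\partial_xh^s\|_\infty=O(s)$, and $u$ is bounded in $H^3$ between times $0$ and $t$. So the right side is $O(s^{-2})$ in $L^2$.

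Hence $\mathcal U(t)^*f^s-e^{-it\partial_x^2}f^s\to0$. Using (10),
$$e^{isH_t}e^{-isH^0_t}e^{-it\partial_x^2}f=e^{isH_t}e^{-it\partial_x^2}f^s=e^{isH_t}\mathcal U(t)^*f^s+o(1)=\mathcal U(t)^*f+o(1).$$
On the other hand, with $\kappa=1/(2t)$,
$$e^{isH_t}e^{-isH_t^0}=M_\kappa^*e^{2itsL_{M_\kappa u_0}}e^{-2itsD}M_\kappa\longrightarrow\Omega_t\quad\text{strongly}.$$
So $\Omega_te^{-it\partial_x^2}=\mathcal U(t)^*$, which is (2). ∎

We need two elementary estimates. Let $u\in L^2$ lie in $\operatorname{Dom}L_u$. Then $u$ is bounded, so $u\in H^1$. By the Bernstein and Gagliardo–Nirenberg inequalities, for every $\Lambda>0$,
$$\|u_x\|\le\|L_uu\|+C\|u\|_{L^6}^3\le\|L_uu\|+C\Lambda\|u\|^3+C\|1_{|D|>\Lambda}u\|^2\|u_x\|.\tag{11}$$

Next let $k\ge2$ and $v=u-a\in H^{k-1}\cap\operatorname{Dom}L_u^k$. The operator $u\Pi\bar u$ is bounded on $H^j$ for $0\le j\le k-1$, so $L_u^k-D^k$ maps $H^{k-1}$ to $L^2$. Hence
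$$\|D^kv\|\le\|L_u^kv\|+C(k,a,\|v\|_{H^{k-1}}).\tag{12}$$

**Proof of Theorem 1.** Since $\Sigma(u_0)$ is compact, $I(u_0)$ is an open interval around $0$.

Let $I'\subset I(u_0)$ be a compact interval, which we may assume contains $0$. The set $Z=\{1/(2t):t\in I',\,t\ne0\}$ is closed. Apply (R) with this $Z$ and $J=\mathbb R$, and then Lemma 7. We find that $U(t)$ is unitary and depends on the datum in a Lipschitz way in operator norm, uniformly for $t\in I'$. This gives the bound in part 2. It also gives continuity of $u$ at every $t\neq0$, because $\kappa\mapsto M_\kappa u_0$ is continuous in $L^2$.

At $t=0$ we use (9). With $\kappa=1/(2t)$ and $\pm=\operatorname{sgn}t$, it gives
$$\|(\Omega_t-1)f\|^2\le C'\int_0^\infty\big\|\Pi\big(e^{-i|\kappa|sx}\,\overline{u_0(x)}f(x\mp s)\big)\big\|^2ds .$$
For almost every $s$, the integrand tends to $0$ as $|\kappa|\to\infty$. It is dominated by $\|\bar u_0f(\cdot\mp s)\|^2$, which is integrable in $s$. So $\Omega_t\to1$ strongly, and by unitarity $\Omega_t^*\to1$ strongly. Thus $u$ is continuous.

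For every $u_0\in L^2$ and nonzero $t\in I(u_0)$ we have
$$U(t)^*XU(t)=2tA_{1/(2t)}(u_0),\qquad L_{u(t)}=U(t)L_{u_0}U(t)^*.\tag{13}$$
The first identity is the intertwining property in Lemma 7. By Lemma 8, the second holds on the classical lifespan when $u_0\in H^3$. We extend it to all data below.

Wherever the second identity holds, the quantities $\|L_{u(t)}^ku(t)\|$ are conserved. Then (11) and (12) give the following.

**(B)** *If $u_0\in H^k$, then $u(t)$ is bounded in $H^k$ on every set of times on which $e^{-it\partial_x^2}u(t)$ is precompact in $L^2$.*

Indeed, precompactness makes $\|1_{|D|>\Lambda}u(t)\|$ uniformly small for large $\Lambda$.

Suppose $u_0\in H^3$ and an endpoint of the classical lifespan lies in $I(u_0)$. Since $U(t)u_0$ is continuous up to that endpoint, (B) bounds the $H^3$ norm there. This contradicts (F1), and proves part 1.

The second identity in (13) now extends to all $L^2$ data by approximation, since $U(t)$ and the resolvents converge in norm. So (B) holds in general, which proves part 3. ∎

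## 5. Proof of Theorem 2

**Lemma 9.** *Let $v_n\in L^2$ and $f_n\in\operatorname{Dom}L_{v_n}$ satisfy*
$$\|v_n-f_n\|\to0,\qquad\|f_n\|^2\to2\pi,\qquad\|L_{v_n}f_n\|=o(\|f_n\|_\infty^2).$$
*Then the $L^2$ distance from $f_n$ to $\mathcal M$ tends to $0$.*

*Proof.* The hypotheses and the conclusion are invariant under translation and $L^2$ scaling. So we may assume $|f_n(0)|=\|f_n\|_\infty=1$. Then $g_n=\Pi(\bar v_nf_n)$ is bounded in $L^2$, and
$$Df_n=f_ng_n+L_{v_n}f_n+(v_n-f_n)g_n .$$
The first term is bounded in $L^2$, the second tends to $0$ in $L^2$, and the third tends to $0$ in $L^1$. Hence $|f_n(x)-f_n(y)|\le C|x-y|^{1/2}+o(1)$, uniformly in $x$ and $y$.

Every subsequence therefore has a further subsequence converging, locally uniformly and weakly in $L^2$, to some $f$ with $|f(0)|=1$. Along it, $g_n\rightharpoonup\Pi|f|^2$, so $Df=f\,\Pi|f|^2\in L^2$. By (F3), $f\in\mathcal M$. Since $\|f\|^2=2\pi$, the convergence is strong. ∎

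Put $\kappa_*=1/(2T)$, with $\kappa_*=0$ if $T=\infty$, and let $A=A_{\kappa_*}(u_0)$. By (5), we can normalize the eigenfunctions $\phi_j$ of $A$ so that $\|\phi_j\|^2=\langle u_0,\phi_j\rangle=2\pi$. Then
$$u_0=u_c+\sum_{j=1}^N\phi_j,\qquad u_c\perp\phi_1,\dots,\phi_N .$$
We apply $U(t)$ to each term.

**Step 1: the radiation.** Put $w=M_{\kappa_*}u_0$ and $w_t=M_{1/(2t)}u_0$. Then $w_t\to w$ in $L^2$ as $t\uparrow T$.

Let $J$ be a bounded open set whose closure contains no $\lambda_j$. Let $f$ have compact $L_w$-spectral support in $J$. Choose $\chi\in C_c(J;[0,1])$ equal to $1$ on that support. By (R), $w$ and $w_t$ are $(C,J)$-regular for $t$ near $T$.

Write $1=\chi(L_{w_t})+(1-\chi(L_{w_t}))$. We estimate the first part by (8). For the second part we use $\chi(L_w)e^{-isL_w}f=e^{-isL_w}f$. This gives
$$\sup_s\|(e^{isL_{w_t}}e^{-isL_w}-1)f\|\le\big(C'\|w_t-w\|+2\|\chi(L_{w_t})-\chi(L_w)\|\big)\|f\|\longrightarrow0 .$$
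Since $W_+(w_t)^*f=\lim_{s\to\infty} e^{isD}e^{-isL_{w_t}}f$, it follows that $W_+(w_t)^*f$ is Cauchy as $t\uparrow T$.

Such vectors $f$ are dense in the orthogonal complement of the eigenfunctions of $L_w$. Therefore $u_+=\lim_{t\uparrow T}\Omega_t^*u_c$ exists, and
$$U(t)u_c=e^{it\partial_x^2}u_++o(1),\qquad\|u_+\|=\|u_c\|.$$

**Step 2: location of the bubbles.** Let $h\in L^2$. By (13), the image of $|U(t)h|^2dx$ under $x\mapsto x/(2t)$ is the spectral measure of $A_{1/(2t)}(u_0)$ at $h$. By strong resolvent convergence, it converges weakly to the spectral measure of $A$ at $h$.

For $h=\phi_j$ the limit is $2\pi\delta_{\lambda_j}$. For $h=u_0-\phi_j$ the limit has no atom at $\lambda_j$.

Fix $j$ and a sequence $t_n\uparrow T$, and put $\psi_n=U(t_n)\phi_j$. We can choose $r_n\downarrow0$ so that the intervals
$$B_n=\{|x/(2t_n)-\lambda_j|\le r_n\},\qquad B_n'=\{|x/(2t_n)-\lambda_j|\le2\sqrt{r_n}\}$$
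satisfy
$$\|\psi_n\|_{L^2(\mathbb R\setminus B_n)}\to0,\qquad\|u(t_n)-\psi_n\|_{L^2(B_n')}\to0.\tag{14}$$

**Step 3: shape of the bubbles.** Put $b_n=1/(t_n\sqrt{r_n})$ and
$$h_n=U(t_n)\,1_{[-b_n,b_n]}(L_{u_0}-\lambda_j)\,\phi_j .$$
If $T=\infty$, then $h_n=\psi_n$. If $T<\infty$, then $b_n\to\infty$. In both cases $\|h_n-\psi_n\|\to0$. By (13), $\|(L_{u(t_n)}-\lambda_j)h_n\|\le\sqrt{2\pi}\,b_n$.

Let $0\le\chi_n\le1$ be a smooth cutoff, equal to $1$ on $B_n$ and supported in $B_n'$, with $|\chi_n'|\le b_n$. The kernel of $[\Pi,\chi_n]$ is bounded by $b_n/(2\pi)$. So
$$\|[L_{u(t_n)},\chi_n]\|\le b_n\Big(1+\frac{\|u_0\|^2}{2\pi}\Big).$$

Put $f_n=\chi_nh_n$ and $v_n=1_{B_n'}u(t_n)$. By (14), $\|f_n-\psi_n\|\to0$ and $\|v_n-f_n\|\to0$. Moreover
$$(L_{v_n}-\lambda_j)f_n=1_{B'_n}(L_{u(t_n)}-\lambda_j)f_n=O_{L^2}(b_n).$$
The interval $B_n$ has length $4t_nr_n$ and carries mass $2\pi-o(1)$ of $f_n$. So $\|f_n\|_\infty^2\ge b_n/\sqrt{r_n}$ for large $n$.

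Lemma 9 now applies to $e^{-i\lambda_jx}v_n$ and $e^{-i\lambda_jx}f_n$. As the sequence $t_n$ was arbitrary,
$$\operatorname{dist}\big(e^{-i\lambda_jx}U(t)\phi_j,\ \mathcal M\big)\to0\qquad\text{as }t\uparrow T.$$
This proves the decomposition. Step 2 forces $x_j(t)/(2t)\to\lambda_j$ and $\rho_j(t)/t\to0$.

If $T<\infty$, then $T\notin I(u_0)$, so $N\ge1$. If $T=\infty$ and $N=0$, the solution scatters by Step 1.

If $T=\infty$ and $N\ge1$, the limiting mass distribution in the variable $x/(2t)$ has an atom. For a free wave this limit is a spectral measure of $D$, which has no atoms. So the solution does not scatter.

Negative times are treated in the same way, with $W_-$ in place of $W_+$. ∎

## 6. Proof of Theorem 3

By Theorems 1 and 2,
$$\mathcal G=\{u_0\in L^2:\ \Sigma(u_0)=\emptyset\}.$$
Statement (R) with $Z=J=\mathbb R$ shows that $\mathcal G$ is open. Together with Lemma 7, it gives the Lipschitz bound for all times. Lemma 5 shows that $\mathcal G$ contains all data of mass below $2\pi$. For $u_0\in\mathcal G$, the curve $e^{-it\partial_x^2}u(t)$ is continuous and has limits at $\pm\infty$, so (B) gives the $H^k$ bounds. This proves part 2.

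Density comes from a dimension count. The next lemma shows that $(\kappa,\lambda)\in\Sigma(u)$ imposes three independent real conditions on $u$, while $(\kappa,\lambda)$ supplies only two parameters.

**Lemma 10.** *Let $u\in Y$ and $(\kappa,\lambda)\in\Sigma(u)$. If $\mathcal H=L^2_+$, assume also that $\kappa\ne0$. Put $\Theta=\Theta_{\kappa,\lambda}$ and $w_0=\Theta u$. There is a smooth map $F$ from a neighbourhood of $w_0$ in $L^2$ to $\mathbb R\times\mathbb C$ such that:*

- *$F(w)=0$ whenever $0$ is an eigenvalue of $L_w$;*
- *the real-linear map $dF(w_0)$ sends $\Theta\mathcal H$ onto $\mathbb R\times\mathbb C$.*

*Proof.* **Construction of $F$.** Regard $K(w)=K_w(0)$ as an operator on $L^2_+$. It is a continuous real-quadratic function of $w$.

By Lemma 5 and its proof, $\ker(1-K(w_0))$ is spanned by a unit vector $g_0$. We have $\int w_0g_0=0$ and $g_0=\Pi(\bar w_0\phi)$, where $\phi=R_0(0)w_0g_0\in L^2$ is the eigenfunction. By (6), $K(w_0)^*g_0=g_0$. Put
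$$S(w)=1-K(w)+\langle\cdot,g_0\rangle g_0,\qquad S_0=S(w_0).$$
If $S_0g=0$, pairing with $g_0$ gives $\langle g,g_0\rangle=0$, and then $g=0$. By the Fredholm alternative $S_0$ is invertible, and so is $S(w)$ for $w$ near $w_0$.

Define $g(w)=S(w)^{-1}g_0$, so that $g(w_0)=g_0$, and set
$$F(w)=(F_1,F_2)=\Big(\operatorname{Re}\langle g(w),g_0\rangle-1,\ \int w\,g(w)\Big).$$
Suppose $K(w)g=g\neq0$. Then $g=\langle g,g_0\rangle g(w)$, so $\langle g(w),g_0\rangle=1$. Also $\int wg=0$ by (6). Hence $F(w)=0$.

**The differential.** The derivative of $g(w)$ at $w_0$ in the direction $\delta$ is
$$S_0^{-1}\big(\Pi(\bar\delta\phi)+\Pi\bar w_0R_0(0)(\delta g_0)\big).$$
For $\delta=w_0\in\Theta\mathcal H$ this equals $2g_0$, so $dF(w_0)w_0=(2,0)$. It remains to show that $dF_2(w_0)$ maps $\Theta\mathcal H$ onto $\mathbb C$.

Let $b=\Pi\bar w_0$ and $k=(S_0^*)^{-1}b$. By Fubini's theorem,
$$dF_2(w_0)\delta=\int\delta\,g_0\,m+\int\bar\delta\,\phi\,\bar k,\qquad m(x)=1+i\int_x^\infty\overline{w_0k}.\tag{15}$$

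Clearly $m(+\infty)=1$. Also $m(-\infty)=1+i\bar c$, where $c=\langle k,b\rangle$. Taking imaginary parts in $\langle S_0^*k,k\rangle=\bar c$ and using (6) gives $\frac12|c|^2=\operatorname{Im}\bar c$. Hence $|m(-\infty)|=1$.

Since $x\bar w_0\phi\in L^2$, we have
$$xg_0=c_0+\Pi(x\bar w_0\phi),\qquad c_0=\frac i{2\pi}\int\bar w_0\phi .$$
By (5), $c_0\neq0$. Thus $g_0-c_0/x$ is integrable on $|x|>1$. The function $\phi\bar k$ is integrable too.

Let $\chi\ge0$ be a nonzero test function supported in the half-line $\pm x>0$, and put $\delta_r=\chi(x/r)$. For every $\zeta\in\mathbb C$, (15) gives
$$dF_2(w_0)(\zeta\delta_r)\longrightarrow\zeta\,c_0\,m(\pm\infty)\int\frac{\chi(x)}x\,dx\qquad(r\to\infty).\tag{16}$$
The coefficient of $\zeta$ is nonzero. The range of $dF_2(w_0)$ is a real subspace of $\mathbb C$, hence closed, so it is all of $\mathbb C$. This settles the case $\mathcal H=L^2$.

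If $\mathcal H=L^2_+$, choose the half-line on which $\kappa x<0$. For $\xi\le0$ and large $r$, the phase $-\kappa x^2/2+\lambda x-\xi x$ has derivative $\gtrsim r+|\xi|$ on the support of $\delta_r$. One integration by parts shows that the Fourier transform of $\bar\Theta\delta_r$ is $O((r+|\xi|)^{-1})$ for $\xi\le0$. So
$$\|\delta_r-\Theta\Pi\bar\Theta\delta_r\|=O(r^{-1/2}).$$
Therefore (16) also holds with $\delta_r$ replaced by $\Theta\Pi\bar\Theta\delta_r\in\Theta L^2_+$. ∎

**Random data.** Let $\mathcal Z$ be the set of $(u,\kappa,\lambda)\in Y\times\mathbb R^2$ with $(\kappa,\lambda)\in\Sigma(u)$. In the chiral case we also require $\kappa\ne0$.

The map $(u,\kappa,\lambda)\mapsto\Theta_{\kappa,\lambda}u$ is $C^1$ from $Y\times\mathbb R^2$ to $L^2$. The real span of the $e_n$ is dense in $\mathcal H$. So by Lemma 10, each point of $\mathcal Z$ has an open neighbourhood $\mathcal N$, and there are indices $n_1,n_2,n_3$, such that:

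- the $C^1$ map $G(u,\kappa,\lambda)=F(\Theta_{\kappa,\lambda}u)$ vanishes on $\mathcal Z\cap\mathcal N$;
- its derivatives in the directions $e_{n_1},e_{n_2},e_{n_3}$ are linearly independent throughout $\mathcal N$.

By separability, countably many such neighbourhoods cover $\mathcal Z$. Fix one, and let $\mathcal B\subset Y$ be the projection of $\{G=0\}\cap\mathcal N$. This is an $F_\sigma$ set.

For each $y\in Y$, consider
$$\Big\{(\sigma,\kappa,\lambda)\in\mathbb R^3\times\mathbb R^2:\ \Big(y+\sum_i\sigma_ie_{n_i},\kappa,\lambda\Big)\in\mathcal N\cap\{G=0\}\Big\}.$$
By the implicit function theorem, this set is empty or a two-dimensional $C^1$ manifold. Its projection to $\sigma\in\mathbb R^3$ therefore has Lebesgue measure zero.

Now condition on all the $\xi_n$ other than $\xi_{n_1},\xi_{n_2},\xi_{n_3}$. These three have a joint density, so the random datum lies in $\mathcal B$ with probability zero.

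It follows that, almost surely, $\Sigma(u_0)=\emptyset$ if $\mathcal H=L^2$, and $I(u_0)=\mathbb R$ if $\mathcal H=L^2_+$.

**Density.** Take $u_*,e_n\in\mathcal S\cap\mathcal H$ with $\sum_n(\|e_n\|_Y+\|e_n\|_{H^s})<\varepsilon$, and take $\xi_n$ uniform on $[-1,1]$. This produces data with the required property within distance $\varepsilon$ of $u_*$ in $H^s$. Since $\mathcal S\cap\mathcal H$ is dense in $H^s\cap\mathcal H$, the density statements follow.

By Theorem 1, each set $\{u_0:[-n,n]\subset I(u_0)\}$ is open. So the data with global solutions form a $G_\delta$. This proves parts 1 and 3.

**Part 4.** The set in question contains all large multiples of any nonzero element of $H^1_+$.

For $u\in H^1_+$, the spaces $L^2_\pm$ reduce $L_u$, and $L_u=D$ on $L^2_-$. So all eigenfunctions are chiral. On $L^2_+$ the essential spectrum is $[0,\infty)$, because $u\Pi\bar u$ is relatively compact with respect to $D$. By hypothesis,
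$$\langle L_{u_0}u_0,u_0\rangle=\langle Du_0,u_0\rangle-\tfrac12\|u_0\|_{L^4}^4<0 .$$
So $L_{u_0}$ has an eigenvalue $\lambda_j<0$.

Suppose the solution is global. By Theorem 1 and (F1), $u(t)\in H^1_+$. By (13), $U(t)\phi_j$ is an eigenfunction of $L_{u(t)}$, so it is chiral. The $j$-th soliton in Theorem 2 has mass $2\pi(1-e^{-2|\lambda_j|\rho_j(t)})$ at negative frequencies. Hence $\rho_j(t)\to0$.

This soliton therefore tends to $0$ in $H^{-s}$ for every $s>0$. Its inner product with $u(t)$ tends to $\langle\phi_j,u_0\rangle=2\pi$. So $\|u(t)\|_{H^s}\to\infty$. ∎

## 7. Proof of Theorem 4

Let $u=a+v$ be a chiral classical solution. By Section 4, the quantities $\|v\|$, $\langle L_uv,v\rangle$ and $\|L_u^kv\|$ for $k\le3$ are conserved. By (12), a bound on $\|v(t)\|_{H^1}$ gives a bound on $\|v(t)\|_{H^3}$. So by (F1), $\|\partial_xu(t)\|\to\infty$ at any finite endpoint of the lifespan.

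**Below the threshold.** Let $a=1$. The Cauchy–Schwarz inequality on the Fourier side gives the estimate of [GL],
$$\|\Pi|v|^2\|^2\le\frac{\|v\|^2}{2\pi}\langle Dv,v\rangle .$$
Put $\theta=\|v\|/\sqrt{2\pi}<1$. Since $\Pi(\bar uv)=v+\Pi|v|^2$,
$$\langle Dv,v\rangle\le\langle L_uv,v\rangle+\big(\|v\|+\theta\langle Dv,v\rangle^{1/2}\big)^2 .$$
So $v$ is bounded in $H^{1/2}$, and hence in $L^p$ for $2\le p<\infty$. Then $Dv=L_uv+u\Pi(\bar uv)$ is bounded in $L^2$. The solution is therefore global, and $v$ is bounded in $H^3$.

**Blow-up.** Let $\alpha,\beta,\kappa>0$, and put
$$\sigma=\alpha+\beta,\qquad p=\alpha\beta,\qquad\gamma=\sqrt{2p\sigma},\qquad q(x)=(x+i\alpha)(x+i\beta).$$
Assume $(p\sigma\kappa)^2<\sigma^2+p$. Define $\zeta$ by $\operatorname{Re}\zeta=p\sigma\kappa$, $|\zeta|^2=\sigma^2+p$ and $\operatorname{Im}\zeta>0$. Set
$$u_0=\gamma\,\frac{\kappa x+iq'/q}{x+\zeta},\qquad f=\frac1q,\qquad g=\frac{x+\zeta}{\gamma q}.$$
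Then $u_0\in a+H^\infty_+$ with $a=\gamma\kappa$. Also $g\in L^2_+$ and $(D+\kappa X)f=u_0g$.

Expanding both sides verifies the polynomial identity
$$(x^2+\sigma^2+p)\,\bar q+2ip\sigma\,\bar q'=(x^2-2i\sigma x+p-\sigma^2)\,q .$$
Since $|x+\zeta|^2=x^2+\gamma^2\kappa x+\sigma^2+p$, this identity gives
$$\bar u_0f-g=-\frac{x^2-2i\sigma x+p-\sigma^2}{\gamma\,(x+\bar\zeta)\,\bar q}.$$
The right side decays at infinity and has all its poles in the upper half-plane, so it lies in $L^2_-$. Therefore $\Pi(\bar u_0f)=g$, and
$$(L_{u_0}+\kappa X)f=0 .$$

Since $f\in H^1$ and $xf\in L^2$, the function $f$ is an eigenfunction of $H_t$ for $t=1/(2\kappa)$. If the solution existed at that time, (10) would make $H_t$ unitarily equivalent to $X$, which has no eigenvalues. So the solution blows up at some time $T\le1/(2\kappa)$.

The choice $\alpha=\beta=1$, $\kappa=\frac12$ gives $a=1$ and $\zeta=1+2i$. This is the datum displayed in Theorem 4.

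Finally, $u_0-a=\gamma(iq'/q-\kappa\zeta)/(x+\zeta)$ and $q'/q=(x+i\alpha)^{-1}+(x+i\beta)^{-1}$. Hence
$$\limsup_{\kappa\downarrow0}\|u_0-a\|\le\frac\gamma\sigma\Big(\sqrt{\frac\pi\alpha}+\sqrt{\frac\pi\beta}\Big)=\sqrt{2\pi}\,\frac{\sqrt\alpha+\sqrt\beta}{\sqrt{\alpha+\beta}} .$$
The right side tends to $\sqrt{2\pi}$ as $\alpha/\beta\to0$. The symmetry $u\mapsto a^{-1}u(a^{-4}t,a^{-2}x)$ makes the background equal to $1$ and preserves the $L^2$ distance to the background. This gives blow-up data with $\|u_0-1\|^2<2\pi+\varepsilon$. ∎

## References

- [CFL] A. Chapouto, J. Forlano, T. Laurens, *On the well-posedness of the intermediate nonlinear Schrödinger equation on the line*, arXiv:2511.00302; *Sub-critical well-posedness for the intermediate nonlinear Schrödinger equation on the line*, arXiv:2608.06298.
- [Ch] X. Chen, *Scattering of the defocusing Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2511.06432.
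- [dMP] R. P. de Moura, D. Pilod, *Local well-posedness for the nonlocal nonlinear Schrödinger equation below the energy space*, Adv. Differential Equations 15 (2010).
- [FR] R. L. Frank, L. Read, *Jost solutions and direct scattering for the continuum Calogero–Moser equation*, arXiv:2510.11403.
- [G] P. Gérard, *An explicit formula for the Benjamin–Ono equation*, Tunis. J. Math. 5 (2023).
- [GL] P. Gérard, E. Lenzmann, *The Calogero–Moser derivative nonlinear Schrödinger equation*, Comm. Pure Appl. Math. 77 (2024).
- [H] S. Hadama, *Small-data $L^2$ theory for the intermediate NLS and the Calogero–Moser derivative NLS*, arXiv:2608.01138.
- [HK] J. Hogan, M. Kowalski, *Turbulent threshold for continuum Calogero–Moser models*, Pure Appl. Anal. 6 (2024).
- [JK] U. Jeong, T. Kim, *Quantized blow-up dynamics for Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2412.12518.
- [JKKK] U. Jeong, K. Kim, T. Kim, S. Kwon, *Classification of single-bubble blow-up solutions for Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2601.07410.
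- [K] T. Kato, *Wave operators and similarity for some non-selfadjoint operators*, Math. Ann. 162 (1966).
- [KK] T. Kim, S. Kwon, *Soliton resolution for Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2408.12843.
- [KKK] K. Kim, T. Kim, S. Kwon, *Construction of smooth chiral finite-time blow-up solutions to Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2404.09603.
- [KLMV] R. Killip, T. Laurens, J. Murphy, M. Vişan, *Dispersive decay and scattering for continuum Calogero–Moser models*, arXiv:2609.12985.
- [KLV] R. Killip, T. Laurens, M. Vişan, *Scaling-critical well-posedness for continuum Calogero–Moser models on the line*, Commun. Amer. Math. Soc. 5 (2025).
- [RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.
- [S] R. Sun, *The focusing Calogero–Moser derivative nonlinear Schrödinger equation in the Hardy–Zhidkov space: explicit flow formula and dark multi-solitons*, arXiv:2610.00955.
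- [TZ] S.-F. Tian, T. Zhang, *Soliton resolution conjecture for the Calogero–Moser derivative nonlinear Schrödinger equation in the scaling-critical space*, arXiv:2609.39471.
- [W] Y. Wu, *Simplicity and finiteness of discrete spectrum of the Benjamin–Ono scattering operator*, SIAM J. Math. Anal. 48 (2016).
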